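\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\R{\mathbb R}
\def\pa{\partial}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\cS{\mathcal S}
\def\cO{\mathcal O}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cV{\mathcal V}
\def\cB{\mathcal B}
\def\cK{\mathcal K}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title[Mass concentration beyond the quintic power]{On mass concentration for the focusing NLS beyond the quintic power}
\author{Claude}
\date{Autonomous unpublished manuscript}

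\begin{document}

\begin{abstract}
We study the equation $i\pa_tu+\frac12\Delta u+|u|^{p-1}u=0$ for $p>5$, in any dimension $N\geq1$. We construct finite time blow up solutions which concentrate arbitrarily prescribed amounts of $L^2$ mass at finitely many prescribed points if $N=1$, and on finitely many prescribed spheres if $N\geq 2$. Previously known examples of mass concentration are built on a soliton and require $p\leq5$. Combined with them, our result shows that for every mass supercritical and energy subcritical power there are blow up solutions without a strong $L^2$ limit.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

This paper deals with the focusing nonlinear Schr\"odinger equation
\be\label{nls}
i\pa_tu+\tfrac12\Delta u+|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R^N,
\ee
for mass supercritical powers, that is $s_c=\frac N2-\frac2{p-1}>0$. The factor $\frac12$ can be removed by a dilation. When $s_c<1$ the equation is locally well posed in $H^1$ \cite{GV}, and data of negative energy and finite variance blow up in finite time \cite{Gl}.

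The mass $\int|u|^2$ is conserved, so the measures $|u(t)|^2dx$ stay bounded up to the blow up time. The collapse is called {\it strong} if they converge to a measure with a non zero singular part. In that case a definite amount of mass falls into the singularity, and $u(t)$ has no strong limit in $L^2$. The collapse is called {\it weak} if no mass is absorbed. The problem we address is to determine the pairs $(N,p)$ for which strong collapse occurs.

\subsection{Strong and weak collapse}

For $s_c=0$, blow up solutions never have a strong $L^2$ limit \cite{MT}, and one can concentrate the ground state mass at finitely many given points \cite{Me90}. For $s_c>0$ the question of the $L^2$ limit goes back to Merle \cite{Me89} and Merle and Tsutsumi \cite{MT}. Scaling now points the other way, since a bubble of size $\lambda$ carries a mass $\lambda^{2s_c}$. Accordingly, the self similar solutions of \cite{MRS1} undergo weak collapse.

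Strong collapse has been obtained for $s_c>0$ by wrapping the one dimensional ground state around a sphere. For $p=5$ the sphere stands still, see Rapha\"el \cite{R}, Rapha\"el and Szeftel \cite{RS}, and Zhao \cite{Zh} for several spheres with an additional cubic term. For $N\geq2$ and $1+\frac4N<p<5$ it shrinks to a point. These solutions were predicted in \cite{FGW} and constructed by Merle, Rapha\"el and Szeftel \cite{MRS2} and, for $N=p=3$, by Holmer, Perelman and Roudenko \cite{HPR}. The mechanism stops at $p=5$, because beyond this power the mass of the one dimensional soliton tends to zero with its width. For $p>5$, the standing rings computed by Baruch, Fibich and Gavish \cite{BFG} are self similar and their collapse is weak. To our knowledge, no strong collapse has been constructed for any $p>5$, and in particular for any supercritical power on the line.

There is a second, formal, mechanism, proposed by Zakharov and Kuznetsov \cite{ZK} for $N=p=3$ and related to Talanov's solution \cite{Ta}. Write $u=\sqrt\rho\,e^{iS}$, $v=S_x$, $q=\frac{p-1}2$, and drop the dispersive term. In dimension one this gives the Euler system with negative pressure
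\be\label{euler}
\rho_t+(\rho v)_x=0,\qquad v_t+vv_x=(\rho^q)_x .
\ee
For $t<0$ it has the solution
\be\label{talanov}
\rho=|t|^{-\nu}P_A\Big(\frac x{|t|^\nu}\Big),\quad v=\frac{\nu x}t,\quad
P_A(\xi)=\Big[\frac{\nu(1-\nu)}2(A^2-\xi^2)_+\Big]^{\frac1q},\quad \nu=\frac4{p+3},
\ee
which converges to a Dirac mass. The same solution appears in mean field games \cite{CMP}. Dispersion is formally negligible on \eqref{talanov} exactly when $p>5$, but there are two obstacles. The approximation fails at the edge of the support. Moreover \eqref{euler} is elliptic: the modulational instability amplifies perturbations by a factor $\exp(c|t|^{2\nu-1})$, in both time directions. Passing from \eqref{euler} to \eqref{nls} has been justified before any singularity for analytic data \cite{Ge}, and for Talanov's solution in the integrable cubic case \cite{BJM}, where \eqref{nls} does not blow up. Self similar profiles for the focusing Euler system are studied in \cite{CGSS}. The blow up construction of \cite{MRRS} concerns the defocusing equation, whose Euler system is hyperbolic.

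\subsection{Statement of the result}

We write $r=x$ if $N=1$ and $r=|x|$ if $N\geq2$. Given $r_j$, we let $\Gamma_j=\{r=r_j\}$, we denote by $|\Gamma_j|$ its area (equal to $1$ if $N=1$), and by $\delta_{\Gamma_j}$ the uniform probability measure on it.

\begin{Thm}[Strong collapse for $p>5$]\label{thm1}
Let $N\geq1$, $p>5$ and $k\geq N$. Let $r_1,\dots,r_J$ be distinct real numbers, positive if $N\geq2$, and let $m_1,\dots,m_J>0$. There exist $t_0<0$ and a solution $u\in\mathcal C([t_0,0),H^k(\R^N))$ of \eqref{nls}, of finite variance and radial if $N\geq 2$, which blows up at $t=0$ in the following way.

{\rm(i)} Mass concentration: $u(t)$ converges pointwise outside $\bigcup\Gamma_j$ to some $u^*\in L^2$, and
\be\label{conc}
|u(t)|^2\rightharpoonup\sum_{j=1}^Jm_j\delta_{\Gamma_j}+|u^*|^2\quad\mbox{as }t\uparrow0 .
\ee

{\rm(ii)} Profile: if $A_j>0$ is defined by $|\Gamma_j|\int P_{A_j}=m_j$, then for all $\xi\in\R$,
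$$|t|^\nu\big|u(t,r_j+|t|^\nu\xi)\big|^2\to P_{A_j}(\xi).$$

{\rm(iii)} Blow up speed:
$$|t|^{\frac{p-1}{p+3}}\|\nabla u(t)\|_{L^2}\to\Big(\nu^2\sum_j|\Gamma_j|\int\xi^2P_{A_j}(\xi)d\xi\Big)^{\frac12}.$$
\end{Thm}

Strong collapse is known for $N\geq2$, $0<s_c<1$, $p<5$ by \cite[Theorem 1.2]{MRS2}, and for $N=2$, $p=5$ by \cite{R}. All the other pairs with $0<s_c<1$ have $p>5$. This settles the problem in the energy subcritical range.

\begin{Cor}\label{cor1}
For all $N\geq1$ and all $p$ with $0<s_c<1$, equation \eqref{nls} has a finite time blow up $H^1$ solution which undergoes strong collapse, and thus has no strong $L^2$ limit at the blow up time.
\end{Cor}

{\it Comments on the result.}

\smallskip
{\it 1. Absence of a soliton.} The collapsing core has width $|t|^\nu$, which is much larger than the width $|t|^{1-\nu}$ of a soliton of the same amplitude. This is why the scaling obstruction disappears, and why the masses $m_j$ can be chosen independently of each other. The speed in (iii) exceeds the one dimensional self similar speed $|t|^{-\frac{p+3}{4(p-1)}}$.

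\smallskip
{\it 2. Range of powers.} The theorem covers energy critical and supercritical situations too: for $N\geq3$, all the powers $p>5$ are energy supercritical. We do not assume that $p$ is an integer.

\smallskip
{\it 3. What is not claimed.} We prove no stability statement. We expect these solutions to be unstable in infinitely many directions, which would explain why they are not seen in \cite{BFG}. For $N\geq2$ the mass concentrates on spheres, and we do not construct a collapse to a point.

\medskip
\noindent{\bf Notations.} Throughout the paper $p>5$ and
$$q=\frac{p-1}2,\quad \gamma=\frac q2>1,\quad\beta=\frac1\gamma,\quad\nu=\frac1{1+\gamma},\quad M=\gamma+\frac12,\quad\eta=\min\Big(\frac12,\gamma-1\Big).$$
Observe that $\nu M=1-\frac\nu2<1$. For $(t,x)\in\R^2\setminus\{0\}$ we define the smooth function $d>0$ by $t^2d^{-2\gamma-2}+x^2d^{-2}=1$, so that $d\sim|t|^\nu+|x|$. The bracket $\la f,g\ra$ is the real $L^2$ pairing, and linear means $\R$-linear. The norm of $\Sigma^n$ is $\sum_{j\leq n}\|\la x\ra^{n-j}\nabla^jf\|_{L^2}$.

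\subsection{Strategy of the proof}

As in \cite{MRS2}, \cite{HPR}, we build an approximate solution to arbitrary order, so that linear estimates with a polynomial loss suffice. In those works the linear estimate comes from a coercive functional integrated backwards in time. Here the instability rules this out.

\smallskip
{\bf step 1} Removing the vacuum. The hodograph transform turns \eqref{euler} into an axisymmetric Laplace equation, for which \eqref{talanov} is the potential of a point charge; see \cite{TZ}, \cite{BGU}. We add a line charge of finite total mass. The resulting flow has positive density. Its core leaks, but so slowly that a positive mass survives. Its edge is only logarithmically thin, hence the WKB expansion is valid everywhere.

\smallskip
{\bf step 2} Local solvability. We give up the Cauchy problem and solve the linearized equation near the singular point by duality, as for operators of real principal type \cite{Ho}. The a priori estimate has two parts. At low frequency the equation is elliptic in space time. At high frequency all waves cross the fluid faster than a fixed multiple of $\rho^{q/2}$, and this yields a Morawetz inequality whose weight is explicit in the hodograph plane.

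\smallskip
{\bf step 3} Gluing. Waves emitted by a core come back to it after crossing the origin, or hit another core. Those which arrive at time $t$ have frequency at least $|t|^{-1}$, far above the unstable band. We treat them with a backward energy estimate, and close by a contraction argument.

\smallskip
Sections \ref{sapp} and \ref{smono} carry out the first two steps. Section \ref{sglob} contains the global linear theory, and Theorem \ref{thm1} is proved in section \ref{sconc}.

\section{The approximate solution}\label{sapp}

In sections \ref{sapp} and \ref{smono} the space variable $x$ is one dimensional and the singularity sits at $(t,x)=(0,0)$.

\subsection{A collapsing flow without vacuum}

Let $w=\frac2{\sqrt q}\rho^{q/2}$, so that $q\rho^q=\gamma^2w^2$, and let $D=\pa_t+v\pa_x$. Then \eqref{euler} reads $Dw+\gamma wv_x=0$, $Dv-\gamma ww_x=0$. Suppose that $t(v,w)$ solves
\be\label{epd}
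t_{vv}+t_{ww}+\frac{1+\beta}wt_w=0,\qquad w>0 .
\ee
Then the form
\be\label{dx}
dx=v\,dt+\gamma w(t_v\,dw-t_w\,dv)
\ee
is closed and defines $x(v,w)$. The map $\Psi=(t,x)$ has Jacobian $\gamma w(t_v^2+t_w^2)$, and its local inverses solve \eqref{euler}.

We use polar coordinates $(v,w)=e^s(\cos\omega,\sin\omega)$, $0<\omega<\pi$, and write $\nabla=(\pa_s,\pa_\omega)$ in this section and the next. Then $dx-v\,dt=\gamma w(t_sd\omega-t_\omega ds)$, and therefore
\be\label{metric}
\gamma^2w^2dt^2+(dx-v\,dt)^2=\gamma^2w^2|\nabla t|^2(ds^2+d\omega^2).
\ee
The pair $((\gamma w)^{-1}D,\pa_x)$ is an orthonormal frame for this metric, and $\pa_x$ points in the direction of $(-t_\omega,t_s)$.

Fix a smooth $\mathfrak m\geq0$ with $\mathfrak m(a)=0$ for $a\leq1$ and $\mathfrak m(a)=a^{-2}$ for $a\geq2$. Our solution of \eqref{epd} is
\be\label{deft}
t=-\frac{1+2\int\mathfrak m}{(v^2+w^2)^{\frac{1+\beta}2}}+\sum_\pm\int_\R\frac{\mathfrak m(a)\,da}{((v\mp e^a)^2+w^2)^{\frac{1+\beta}2}}=:-e^{-(1+\beta)s}T(s,\omega).
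\ee
It is even in $v$, so we may normalize $x=0$ on $\omega=\frac\pi2$. For $s_0$ large and $k\geq0$ let
$$\cO_k=\{s>s_0+k,\ T>-2^{-k}\}.$$
We say that $f\in\cS^m$ if $f$ is smooth on some $\cO_k$ and $|\nabla^jf|\lesssim_{j,\e}e^{-\beta(m-\e)s}$ for all $j$ and all $\e>0$.

\begin{Lemma}[The limiting flow]\label{flow}
{\rm(i)} $\Psi$ is a local diffeomorphism on $\cO_0$, and $d\circ\Psi\sim e^{-\beta s}$. The derivatives $\pa_x$ and $\pa_t$ map $\cS^m$ to $\cS^{m-1}$ and $\cS^{m-\gamma-1}$ respectively, and
$$\rho^{\pm1}\in\cS^{\mp1},\qquad v\in\cS^{-\gamma},\qquad(w|\nabla t|)^{\pm1}\in\cS^{\pm1}.$$

{\rm(ii)} On $\{T\geq0\}$, up to an angle $o(1)$ as $s\to\infty$, the direction of $\pa_x$ in the $(s,\omega)$ plane is $(0,1)$ if $|\omega-\frac\pi2|\leq\frac\pi4$, lies in the first quadrant if $\omega\leq\frac\pi2$, and lies in the second quadrant if $\omega\geq\frac\pi2$.

{\rm(iii)} For small $\delta$, $\Psi$ has a smooth right inverse on $H_\delta=\{t\leq0,\ 0<d<\delta\}$. The corresponding solution of \eqref{euler} satisfies $\rho\lesssim d^{-1}$, $|v|\lesssim d^{-\gamma}$ and, for some $C_0>1/\nu$,
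\be\label{tail}
\rho\lesssim\frac1{|x|\log^2|x|}\quad\mbox{for }|x|\geq C_0|t|^\nu .
\ee
As $t\uparrow0$ with $\xi=x/|t|^\nu$ fixed, $|t|^\nu\rho\to P_{1/\nu}(\xi)$, and $|t|^{1-\nu}v\to-\nu\xi$ if $|\xi|<1/\nu$.
\end{Lemma}

\begin{proof}
By symmetry we take $\omega\leq\frac\pi2$ in the estimates.

{\bf step 1} The function $T$. For $s\geq2$ we have $T=1+\frac2s-I$, where
$$I=\int\mathfrak m(s+a)\mathfrak k(a,\omega)\,da,\qquad\mathfrak k=\sum_\pm(1\mp2e^a\cos\omega+e^{2a})^{-\frac{1+\beta}2}-2\cdot{\bf 1}_{a<0}.$$
Here $|\pa_\omega^j\mathfrak k|\lesssim e^{-|a|/2}(|a|+\omega)^{-1-\beta-j}$ and $|\mathfrak m^{(i)}(s+a)|\lesssim s^{-2-i}\la a\ra^{2+i}$. Hence
\be\label{estI}
|\pa_s^i\pa_\omega^jI|\lesssim s^{-2-i}\omega^{-\beta-j}.
\ee
Substituting $a=\omega a'$ and using dominated convergence, we also find
\be\label{asI}
s^2\omega^\beta I\to c_\beta,\qquad s^2\omega^{1+\beta}I_\omega\to-\beta c_\beta\qquad\mbox{as }(s,\omega)\to(\infty,0),
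\ee
with $c_\beta=\int(1+a^2)^{-(1+\beta)/2}da$.

Thus $T=1+o(1)$ and $T_\omega=o(1)$ when $\omega$ stays away from $0$, while $T_\omega>0$ for small $\omega$. In particular the slices $\{s=\mbox{const}\}$ of $\cO_k$ are intervals centered at $\frac\pi2$. On $\cO_0$ we have $s^{-2}\omega^{-\beta}\lesssim1$, so $T\leq1+o(1)$, $T_s=O(1/s)$, and $1/\omega$ and all the derivatives of $T$ grow at most polynomially in $s$. Where $T\leq\frac12$, we have $\omega^\beta\sim s^{-2}$ and $T_\omega\sim1/\omega$. Consequently the vector
$$e^{(1+\beta)s}(-t_\omega,t_s)=\big(T_\omega,(1+\beta)T-T_s\big)$$
has length bounded from below on $\cO_0$, and (ii) follows.

{\bf step 2} The function $x$. From \eqref{dx} and $\gamma(1+\beta)=\gamma+1$,
$$\pa_\omega(x-vt)=wt+\gamma wt_s=\gamma e^{-\beta s}(T-T_s)\sin\omega .$$
We integrate from $\frac\pi2$ using \eqref{estI} and get
\be\label{asx}
x=-e^{-\beta s}\big[(\gamma+T)\cos\omega+O(1/s)\big].
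\ee
If $T\geq\frac12$ then $|t|^\nu\sim e^{-\beta s}$. Otherwise $\omega$ is small and $\gamma+T>\gamma-1$, so $|x|\sim e^{-\beta s}$. Hence $d\sim e^{-\beta s}$. All the derivatives of $e^{(1+\beta)s}t$ and $e^{\beta s}x$ are polynomially bounded in $s$, and the Jacobian is $\gamma w|\nabla t|^2\gtrsim e^{-(1+2\beta)s}\sin\omega$. Since $\rho$ is a multiple of $w^\beta$, this gives (i).

{\bf step 3} Inversion. The restriction of $\Psi$ to $\cO_0\cap\{T\geq0\}$ is a local diffeomorphism of manifolds with boundary. It is proper over $H_\delta$ for small $\delta$, because $d\sim e^{-\beta s}$ and $\omega\gtrsim s^{-2/\beta}$. It is therefore a covering over the simply connected set $H_\delta$, and it admits a section.

The bounds on $\rho$ and $v$ are immediate. Moreover
$$|t|^\nu\rho=(q/4)^{1/q}T^\nu\sin^\beta\omega,\quad|t|^{1-\nu}v=T^{1-\nu}\cos\omega,\quad\xi T^\nu=-(\gamma+T)\cos\omega+o(1).$$
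Large $|\xi|$ forces $T\leq\frac12$, hence $\sin^\beta\omega\lesssim s^{-2}$, which is \eqref{tail}. Now fix $\xi$ and let $(T_*,\omega_*)$ be a limit point of $(T,\omega)$ as $t\uparrow0$. If $\sin\omega_*>0$, then $T_*=1$ and $\cos\omega_*=-\nu\xi$, so $|\xi|<1/\nu$. If $\sin\omega_*=0$, then $|t|^\nu\rho$ tends to $0$ and $|\xi|=(\gamma+T_*)T_*^{-\nu}\geq1/\nu$. As $q\nu^2/4=\nu(1-\nu)/2$, the limits in (iii) follow.
\end{proof}

From now on, functions on $\cO_k$ are regarded as functions on $H_\delta$ through this section. Multiplying \eqref{deft} by a constant $b>0$ replaces $P_{1/\nu}$ by $P_A$ with $A=b^{1-\nu}/\nu$ and affects none of the arguments below. Any $A>0$ can thus be reached.

\subsection{The linearized Euler system}

\begin{Lemma}\label{hydro}
Let $m'<m$, $f_1\in\cS^{m-2\gamma}$ and $f_2\in\cS^{m-\gamma-1}$ on $\cO_k$. There exist $\psi\in\cS^{m'+1-\gamma}$ and $\zeta\in\cS^{m'}$ on $\cO_{k+1}$ such that
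\be\label{linh}
D\psi-q\rho^q\zeta=f_1,\qquad D\zeta+\rho^{-1}(\rho\psi_x)_x=f_2 .
\ee
Each seminorm of $(\psi,\zeta)$ is bounded by finitely many seminorms of $(f_1,f_2)$.
\end{Lemma}

\begin{proof}
We set $\zeta=(\gamma w)^{-2}(D\psi-f_1)$ and must solve
$$D\big((\gamma w)^{-2}D\psi\big)+\rho^{-1}(\rho\psi_x)_x=f_2+D\big((\gamma w)^{-2}f_1\big).$$
By the continuity equation, the left hand side is the Laplacian of the metric \eqref{metric} with respect to the measure $\rho\,dt\,dx$. This measure is a constant multiple of $w^{\beta-1}$ times the Riemannian volume. After multiplication by $\gamma^2w^2|\nabla t|^2$ the equation therefore becomes
$$\psi_{ss}+(\beta-1)\psi_s+\psi_{\omega\omega}+(\beta-1)\cot\omega\,\psi_\omega=f\in\cS^{m+1-\gamma}.$$

Multiply $f$ by a cut off function of $s$ and $T$ which is supported in $\cO_k$ and equals $1$ on $\cO_{k+1}$, and extend it by zero to $\R\times(0,\pi)$. The orthogonal polynomials in $\cos\omega$ form a basis of $L^2(\sin^{\beta-1}\omega\,d\omega)$ and diagonalize the angular operator, with eigenvalues $-j(j+\beta-1)$. On $e^{zs}$ times the $j$-th polynomial, the full operator acts as multiplication by $(z-j)(z+j+\beta-1)$.

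Choose $m''\in(m'+1-\gamma,m+1-\gamma)$ such that the line $\Re z=-\beta m''$ contains no root. The multipliers are then bounded away from zero on this line, and Plancherel's theorem gives a solution with $e^{\beta m''s}\psi\in L^2(\sin^{\beta-1}\omega\,d\omega\,ds)$. Since $\sin\omega\gtrsim s^{-2/\beta}$ on $\cO_0$, interior elliptic estimates on discs of radius $s^{-C}$ yield the pointwise bounds.
\end{proof}

\subsection{The WKB expansion}

To include curvature terms, we consider
\be\label{nlsloc}
iu_t+\tfrac12u_{xx}+V(x)u+\kappa(x)|u|^{2q}u=0,
\ee
where $V,\kappa$ are real and smooth near $0$, and $\kappa(0)=1$. For $U=e^{R/2+iS}$ the left hand side equals $(-E_1+\frac i2E_2)U$, with
$$E_1=S_t+\tfrac12S_x^2-\kappa e^{qR}-V-\tfrac14R_{xx}-\tfrac18R_x^2,\qquad E_2=R_t+S_xR_x+S_{xx}.$$
Let $S_0\in\cS^{1-\gamma}$ be a primitive of the closed form $v\,dx+(\rho^q-\frac12v^2)dt$.

\begin{Prop}[Approximate solution]\label{wkb}
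For every $m\geq0$ there exist real functions $S,R$ such that
$$S-S_0\in\cS^{1-\gamma+\eta},\qquad R-\log\rho\in\cS^\eta,\qquad E_1,E_2\in\cS^m .$$
\end{Prop}

\begin{proof}
Say that the error has order $a$ if $E_1\in\cS^{a-2\gamma}$ and $E_2\in\cS^{a-\gamma-1}$. For $(S_0,\log\rho)$ it has order $2\eta=\min(1,2\gamma-2)$.

Assume that $(S,R)$ satisfies the first two conditions and has an error of order $a\geq2\eta$. Add to it the solution $(\psi,\zeta)$ of \eqref{linh} with $(f_1,f_2)=-(E_1,E_2)$ and $m'=a-\frac\eta2$. This cancels the old error. Every remaining term is quadratic in $(\psi,\zeta)$, or is a product of $(\psi,\zeta)$ with an earlier correction or with $\kappa-1$, or comes from $\frac14R_{xx}+\frac18R_x^2$. Each of them gains at least $\eta$, so the new error has order $a+\frac\eta2$. Finitely many iterations suffice.
\end{proof}

Let $L_{\rm loc}$ be the linearization of \eqref{nlsloc} at $U$. Then $L_{\rm loc}(e^{iS}z)=e^{iS}\cL z$, where
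\be\label{defL}
\cL z=i\cD z+\tfrac12z_{xx}+Zz+W\Re z,\qquad\cD=\pa_t+S_x\pa_x+\tfrac12S_{xx},
\ee
$W=2q\kappa|U|^{2q}$ and $Z=-E_1-\frac14R_{xx}-\frac18R_x^2$. The operator $\cL$ is formally symmetric in space time. With $W_0=2\gamma^2w^2$ and $Z_0=-(\sqrt\rho)_{xx}/(2\sqrt\rho)$, we have
\be\label{coef}
S_x-v\in\cS^{-\gamma+\eta},\qquad W-W_0\in\cS^{-2\gamma+\eta},\qquad Z-Z_0\in\cS^{-2+\eta}.
\ee

\begin{Cor}\label{smoothsolve}
Let $b'<b$, and let $F_1\in\cS^{b-\gamma-1}$, $F_2\in\cS^{b-2}$ be real. There exists $\mathfrak z\in\cS^{b'+\gamma-1}+i\cS^{b'}$ such that
$$\cL\mathfrak z-(F_1+iF_2)\in\cS^{b'-\gamma-1+\eta}+i\cS^{b'-2+\eta},$$
with bounds in terms of finitely many seminorms of $(F_1,F_2)$.
\end{Cor}

\begin{proof}
Take $\mathfrak z=\sqrt\rho\,(\frac12\zeta+i\psi)$, where $(\psi,\zeta)$ solves \eqref{linh} with $f_1=-F_1/\sqrt\rho$ and $f_2=2F_2/\sqrt\rho$. We have
$$(D+\tfrac12v_x)(\sqrt\rho\,\psi)=\sqrt\rho\,D\psi,\qquad(\tfrac12\pa_x^2+Z_0)(\sqrt\rho\,\psi)=\frac{(\rho\psi_x)_x}{2\sqrt\rho}.$$
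Hence the remainder consists of the terms coming from \eqref{coef}, and of $(\frac12\pa_x^2+Z)\Re\mathfrak z\in\cS^{b'+\gamma-3}$.
\end{proof}

\section{Monotonicity formula and local solvability}\label{smono}

\subsection{The dual estimate}

Let $\Omega=\{t<0,\ d<\delta\}$ and
$$|f|_{n,\theta}=\sum_{j\leq n}\|d^{Mj-\theta}\pa_x^jf\|_{L^2(\Omega)}.$$

\begin{Prop}[Local solvability]\label{local}
There is $C_*=C_*(p)>0$ such that the following holds. Let $n\geq0$, $\theta\geq Mn+C_*$, and let $U$ be given by Proposition \ref{wkb}. If $\delta$ is small enough, there is a linear map $f\mapsto\varphi$, defined for functions $f$ on $\{t<0\}$ supported in $\Omega$, such that
$$L_{\rm loc}\varphi=f\ \mbox{ in }\Omega,\qquad|\varphi|_{n+1,\theta-1}\lesssim|f|_{n,\theta}.$$
\end{Prop}

No initial or boundary condition is imposed on $\varphi$. To state the dual estimate, let $\chi_\ell=\chi_1(d/\ell)$, $\ell\in2^{\mathbb Z}$, be a dyadic partition of unity. At scale $\ell$ we set
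$$t=\ell^{\gamma+1}\tau,\qquad x=\ell y,\qquad h=\ell^{\gamma-1},\qquad\Lambda=\ell^{1-M}=h^{-1}\ell^{-\frac12},$$
and
$$\|f\|_r=\big\|\la\pa_y\ra^r\la\pa_y/\Lambda\ra^{-n-\frac12}f\big\|_{L^2(d\tau dy)} .$$
Let $z=a+ic\in\mathcal C_c^\infty(\Omega)$, $g=\cL z$ and $\alpha=a/h$. We keep the names $\cD,W,Z$ for the rescaled quantities $\ell^{\gamma+1}\cD$, $\ell^{2\gamma}W$, $\ell^2Z$, and do the same for $D$ and $W_0$. Then
\be\label{sys}
\begin{aligned}
-\cD c+\tfrac12h^2\alpha_{yy}+W\alpha+h^2Z\alpha&=h\ell^2\Re g,\\
\cD\alpha+\tfrac12c_{yy}+Zc&=\ell^2\Im g .
\end{aligned}
\ee
Given an exponent $\vartheta$, define
$$N_\ell=\|\chi_\ell c\|_{\frac12}+\|\chi_\ell\alpha\|_{-\frac12}+h\|\chi_\ell\alpha\|_{\frac12},\qquad\cN=\sup_\ell\ell^\vartheta N_\ell,\qquad\cG=\sup_\ell\ell^\vartheta\|\chi_\ell g\|_{-\frac12}.$$
Both suprema are finite since $z$ has compact support.

\begin{Prop}[Dual estimate]\label{dual}
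If $\vartheta\geq Mn+C_*$ and $\delta$ is small enough, then $\cN\lesssim\cG$ for all $z\in\mathcal C_c^\infty(\Omega)$.
\end{Prop}

\begin{proof}[Proof of Proposition \ref{local} assuming Proposition \ref{dual}]
We have $\|\chi_\ell z\|_{1/2}\leq N_\ell$, $\pa_y/\Lambda=\ell^M\pa_x$ and $\la\xi/\Lambda\ra\leq\la\xi\ra$. Taking $\vartheta=\theta+\frac\gamma2$ and going back to $L^2(dt\,dx)$, we get
$$\sum_\ell\ell^{2\theta}\|\la\ell^M\pa_x\ra^{-n}\chi_\ell z\|_{L^2}^2\lesssim\sum_\ell\ell^{2\theta-2}\|\la\ell^M\pa_x\ra^{-n-1}\chi_\ell\cL z\|^2_{L^2}.$$
By the Cauchy--Schwarz inequality, $|\la f,z\ra|$ is at most a constant times $|f|_{n,\theta}$ times the square root of the left hand side. The Riesz representation theorem then provides functions $\varphi_\ell$, depending linearly on $f$, such that
$$\la f,z\ra=\sum_\ell\la\varphi_\ell,\chi_\ell\cL z\ra,\qquad\sum_\ell\ell^{2-2\theta}\|\la\ell^M\pa_x\ra^{n+1}\varphi_\ell\|_{L^2}^2\lesssim|f|_{n,\theta}^2 .$$
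Thus $\sum\chi_\ell\varphi_\ell$ solves the problem for $\cL$. Since $M>\gamma$, multiplication by $e^{\pm iS}$ is bounded for the norms $|\cdot|_{n,\theta}$, and we may pass from $\cL$ to $L_{\rm loc}$.
\end{proof}

In the rest of this section, $\e>0$ is a small number to be chosen last, and $\lambda=\ell^{-\e}$. Exponents $C$ may depend on $n$ and $\vartheta$ but not on $\e$. Exponents $C_p$ depend only on $p$. A function is {\it admissible} if it is supported in $\{\lambda^{-2}\ell\leq d\leq\lambda^2\ell\}$ and each of its $(\tau,y)$ derivatives is $O(\lambda^C)$. The coefficients of \eqref{sys} become admissible after multiplication by an admissible cut off, and we always assume this has been done.

Let $\cM_\ell=\ell^{-\vartheta}(\cN+\cG)$. For admissible $\chi$,
\be\label{big}
\|\chi c\|_{\frac12}+\|\chi\alpha\|_{-\frac12}+h\|\chi\alpha\|_{\frac12}+\|\chi g\|_{-\frac12}\lesssim\lambda^C\cM_\ell .
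\ee
We call a norm {\it negligible} if it is $O(\lambda^C\ell^\sigma\cM_\ell)$ for some $\sigma>0$ independent of $\e$. A quadratic expression is negligible if it is $O(\lambda^C\ell^\sigma\cM_\ell^2)$, and $\approx$ means equality up to such terms.

\subsection{Low frequencies}

\begin{Lemma}\label{low}
For admissible $\chi$, the norm $\|\chi c\|_{-1/2}+\|\chi\alpha\|_{-3/2}$ is negligible.
\end{Lemma}

\begin{proof}
Let $k_1,k_2$ be smooth real functions of $(\tau,y)$, of norm at most $1$ in $H^m(\R^2)$, with $m$ large depending on $n$. We apply Corollary \ref{smoothsolve} with
$$b=\vartheta-\gamma-\tfrac\eta4,\quad b'=\vartheta-\gamma-\tfrac\eta2,\quad F_1=\ell^{b-\gamma-1}\chi_\ell k_1,\quad F_2=\ell^{b-2}\chi_\ell k_2 .$$
The relevant seminorms of $F_1,F_2$ are bounded uniformly in $\ell$. Let $\mathfrak r$ be the remainder in that corollary. By symmetry of $\cL$,
$$\la z,F_1+iF_2\ra=\la g,\mathfrak z\ra-\la z,\mathfrak r\ra .$$

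The left hand side equals $\ell^{\vartheta-\eta/4}\int(\chi_\ell\alpha k_1+\chi_\ell ck_2)\,d\tau dy$. We split the right hand side with the partition $\chi_{\ell'}$. At scale $\ell'$ the volume element is $\ell'^{\gamma+2}$ and $a=\ell'^{\gamma-1}\alpha$. Up to an arbitrarily small loss in the exponents, the $\mathfrak r$ term is thus bounded by $\ell'^{\,b'+\gamma+\eta-\vartheta}\cN=\ell'^{\,\eta/2}\cN$, and the $g$ term by $\ell'^{\,2-\eta/2}\cG$. These bounds are summable, whence
$$\|\chi_\ell\alpha\|_{H^{-m}(\R^2)}+\|\chi_\ell c\|_{H^{-m}(\R^2)}\lesssim\ell^{\eta/4}\cM_\ell .$$
Summing over scales, the same holds for $\chi$ with an extra factor $\lambda^C$.

Next, \eqref{sys} and \eqref{big} give $\|\pa_\tau(\chi c)\|_{-3}+\|\pa_\tau(\chi\alpha)\|_{-3}\lesssim\lambda^C\cM_\ell$. Let $\xi,\xi_0$ be the variables dual to $y,\tau$, and let $L\geq1$. We use \eqref{big} for $|\xi|>L$, the time derivative for $|\xi|\leq L$ and $|\xi_0|>L^4$, and the $H^{-m}$ bound in the remaining region. This gives
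$$\|\chi c\|_{-\frac12}+\|\chi\alpha\|_{-\frac32}\lesssim\lambda^C(L^{-1}+L^{4m}\ell^{\eta/4})\cM_\ell ,$$
and we choose $L=\ell^{-\eta/(32m)}$.
\end{proof}

\subsection{The Morawetz identity}

Let $p_+(\xi)$ be smooth, equal to $0$ for $\xi\leq1$ and to $1$ for $\xi\geq2$. Let $\mathsf m(\xi)=\la\xi/\Lambda\ra^{-n-1/2}$, and let $\Pi$ be the Fourier multiplier in $y$ with symbol $p_+\mathsf m$. Fix admissible cut offs $\tilde\chi,\chi$ such that $\tilde\chi=1$ on
$$\mathcal Z=\{\ell/\lambda\leq d\leq100\lambda\ell\}$$
and $\chi=1$ near the support of $\tilde\chi$. We introduce the complex valued functions
$$\alpha'=\Pi(\chi\alpha),\quad c'=\Pi(\chi c),\quad X=\la\pa_y\ra^{\frac12}c',\quad Y=\la\pa_y\ra^{-\frac12}\alpha',\quad Y_h=h\la\pa_y\ra^{\frac12}\alpha' .$$
By \eqref{big}, the $L^2$ norms of $X,Y,Y_h$ are $O(\lambda^C\cM_\ell)$. All integrals below are in $d\tau\,dy$, and $H^r$ stands for $L^2_\tau H^r_y$.

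\begin{Lemma}\label{moraw}
Let $F,G$ be real, admissible and supported in $\mathcal Z$. Then
\begin{gather}
\int G\big(|X|^2+2W|Y|^2-|Y_h|^2\big)\approx0,\label{vir}\\
\int F_y\big(|X|^2+W_0|Y|^2\big)-(DF)\Im(\overline YX)\approx0 .\label{mor}
\end{gather}
\end{Lemma}

\begin{proof}
{\bf step 1} The localized system. Let $b$ be admissible. We have
$$|\mathsf m(\xi)-\mathsf m(\xi')|\lesssim\frac{\la\xi-\xi'\ra^{n+3}\,\mathsf m(\xi')}{\Lambda+|\xi|},$$
and $p_+(\xi)\neq p_+(\xi')$ implies $|\xi|+|\xi'|\lesssim\la\xi-\xi'\ra$. Schur's test then gives, for all $r,r'$,
\be\label{comm}
\|(\Lambda+|\pa_y|)[\mathsf m,b]f\|_{H^r}\lesssim\lambda^C\|f\|_r,\qquad\|[p_+,b]\mathsf mf\|_{H^{r'}}\lesssim\lambda^C\|f\|_r .
\ee
In particular $[\Pi,b]$ gains one derivative. We claim that
\be\label{sys2}
-\cD c'+\tfrac12h^2\alpha'_{yy}+W\alpha'=r_1+hr_1',\qquad\cD\alpha'+\tfrac12c'_{yy}=r_2,
\ee
where $\|\tilde\chi r_1\|_{H^{1/2}}$, $\|\tilde\chi r'_1\|_{H^{-1/2}}$ and $\|\tilde\chi r_2\|_{H^{-1/2}}$ are negligible. Indeed, applying $\Pi\chi$ to \eqref{sys} produces the following terms.
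\begin{itemize}
\item The source terms enter $r_1'$ and $r_2$ with a factor $\ell^2$. The term $h^2Z\alpha$ enters $r_1'$ with a factor $h$. The term $Zc$ is negligible by Lemma \ref{low}.
\item The commutators of $\mathsf m$ with $\cD$ and $W$ are put in $r_1'$ and $r_2$. By \eqref{comm} and \eqref{big} their size is $\lambda^C(h\Lambda)^{-1}\cM_\ell=\lambda^C\ell^{1/2}\cM_\ell$.
\item The commutators of $p_+$ with $\cD$ and $W$ are smoothing. They are put in $r_1$ and $r_2$, and Lemma \ref{low} applies.
\item The terms with a derivative on $\chi$ are supported away from $\tilde\chi$. On them $\tilde\chi\Pi=[\tilde\chi,\Pi]$ gains one derivative. Those coming from $h^2\alpha_{yy}$ enter $r_1'$ with a factor $h$, and the others are handled by Lemma \ref{low}.
\end{itemize}
We shall also use that
\be\label{lot}
\|c'\|_{H^{1/2}}\|c'\|_{H^{-1/2}},\quad\big(\|c'\|_{H^{1/2}}+\|\alpha'\|_{H^{-1/2}}\big)\|\alpha'\|_{H^{-3/2}},\quad h^2\|\alpha'\|_{L^2}^2
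\ee
are negligible. For the first two this is Lemma \ref{low}, and the last one is at most $h\|Y\|_{L^2}\|Y_h\|_{L^2}$.

{\bf step 2} Equipartition. The operator $Q=\tilde\chi\la\pa_y\ra^{-1/2}G\la\pa_y\ra^{-1/2}\tilde\chi$ is symmetric of order $-1$. Pair the first equation of \eqref{sys2} with $Q\alpha'$, the second with $Qc'$, and subtract. The right hand sides are negligible. As $\cD$ is antisymmetric, the transport terms add up to $\la c',[\cD,Q]\alpha'\ra$, and $[\cD,Q]$ has order $-1$. Up to terms bounded by \eqref{lot}, what remains is half of the left hand side of \eqref{vir}.

{\bf step 3} The conservation law. Write $\cD=\pa_\tau+\tilde v\pa_y+\frac12\tilde v_y$ and let $\mathsf n=\Im(\overline{\alpha'}c')$. Since $W$ is real, \eqref{sys2} implies
$$\pa_\tau\mathsf n+\pa_y(\tilde v\mathsf n)=\tfrac12\pa_y\Im\big(\overline{c'}c'_y+h^2\overline{\alpha'}\alpha'_y\big)+\Im\big(\overline{r_2}c'-\overline{\alpha'}(r_1+hr_1')\big).$$
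We multiply by $F$ and integrate; the last term is negligible by step 1. The functions $\alpha',c'$ have only positive frequencies, on which $\xi-\la\xi\ra=O(\la\xi\ra^{-1})$. Moving half derivatives across the coefficients at the cost of \eqref{lot}, we obtain
$$\int\tfrac12F_y\big(|X|^2+|Y_h|^2\big)-(F_\tau+\tilde vF_y)\Im(\overline YX)\approx0 .$$
We eliminate $Y_h$ by \eqref{vir} with $G=F_y$. Finally, \eqref{coef} allows us to replace $\pa_\tau+\tilde v\pa_y$ by $D$ and $W$ by $W_0$, with an error $O(\lambda^C\ell^\eta\cM_\ell^2)$. This is \eqref{mor}.
\end{proof}

Observe that no derivative of $v$ or $W_0$ appears in \eqref{mor}. This matters, because after rescaling these derivatives are unbounded near the edge of the core.

\subsection{Choice of the weight}

\begin{Lemma}\label{weight}
For small $\ell$ there is a smooth real function $F^\ell$ on $\{t\leq0,\ d\leq2\lambda\ell\}$, vanishing for $d\leq c_0\ell$ with $c_0>0$ fixed, such that
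\be\label{cone}
|DF^\ell|\leq\sqrt{2W_0}\,F^\ell_y,\qquad F^\ell_y\gtrsim\lambda^{-1}\ \mbox{ on the support of }\chi_\ell .
\ee
Its derivatives of order $j$ in $(\tau,y)$ are $O(\lambda^{C_p(1+j)})$.
\end{Lemma}

\begin{proof}
Let $\Theta(a)=\int_{-\infty}^ae^{2a'}\Theta_0(a')da'$, where $\Theta_0$ is smooth and nondecreasing, vanishes for $a\leq-B-1$ and equals $1$ for $a\geq-B$. Here $B$ is a large constant. With $s_\ell=\gamma\log(1/\ell)$ and $\phi=\omega-\frac\pi2$, set
$$F^\ell=\Theta(s_\ell-s+\phi)-\Theta(s_\ell-s-\phi).$$
The support property and the upper bounds follow from Lemma \ref{flow} (i).

We have $\nabla F^\ell=\Theta'_+\,(-1,1)+\Theta'_-\,(1,1)$, where $\Theta'_\pm=\Theta'(s_\ell-s\pm\phi)\geq0$. If $|\phi|\leq\frac\pi4$, this vector makes an angle at most $\frac\pi4$ with $(0,1)$. If $\phi\geq\frac\pi4$, then $\Theta'_-\leq e^{-\pi}\Theta'_+$. The vector then makes an angle at most $\arctan e^{-\pi}$ with $(-1,1)$, and $(-1,1)$ is within $\frac\pi4$ of every direction of the second quadrant. The case $\phi\leq-\frac\pi4$ is symmetric.

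By Lemma \ref{flow} (ii), the angle between $\nabla F^\ell$ and $\pa_x$ is thus always less than $\frac\pi3$. As the metric \eqref{metric} is conformally flat, we get in the original variables
$$|DF^\ell|\leq\sqrt3\,\gamma wF^\ell_x,\qquad F^\ell_x\geq\frac{|\nabla F^\ell|}{2\gamma w|\nabla t|}.$$
Now $2\gamma w=\sqrt{2W_0}$ and $w|\nabla t|\in\cS^1$, and for $B$ large $|\nabla F^\ell|\gtrsim1$ on the support of $\chi_\ell$. Rescaling gives \eqref{cone}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dual}]
We apply \eqref{mor} to $F^\ell$ times a cut off equal to $1$ for $d\leq\lambda\ell$ and to $0$ for $d\geq2\lambda\ell$. By \eqref{cone},
$$|DF^\ell||X||Y|\leq\frac1{\sqrt2}F^\ell_y\big(|X|^2+W_0|Y|^2\big).$$
So for $d\leq\lambda\ell$ the integrand in \eqref{mor} is at least $\frac14F^\ell_y(|X|^2+W_0|Y|^2)$. On the support of $\chi_\ell$ we have $\lambda^{-1}\lesssim W_0\lesssim\lambda$. Using also \eqref{vir} with $G=\chi_\ell^2$, we conclude that, up to negligible terms,
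\be\label{chain}
\int\chi_\ell^2\big(|X|^2+|Y|^2+|Y_h|^2\big)\lesssim\lambda^{C_p}\int_{\lambda\ell\leq d\leq2\lambda\ell}|X|^2+|Y|^2 .
\ee

Since $\alpha$ and $c$ are real, their negative frequencies are the conjugates of the positive ones. By \eqref{comm} and Lemma \ref{low}, the left hand side of \eqref{chain} therefore controls $N_\ell^2$ up to negligible terms. For the same reason, the integral on the right is bounded, up to negligible terms, by the sum of $\|\chi_{\ell'}c\|_{1/2}^2+\|\chi_{\ell'}\alpha\|_{-1/2}^2$ over the boundedly many $\ell'\sim\lambda\ell$.

These norms are taken at scale $\ell$. Passing to scale $\ell'$ costs $\lambda^{Mn+C_p}$, because $\la\ell^M\pa_x\ra^{-1}\lesssim\lambda^M\la\ell'^M\pa_x\ra^{-1}$. We arrive at
$$\ell^\vartheta N_\ell\lesssim\lambda^{Mn+C_p-\vartheta}\cN+\lambda^C\ell^\sigma(\cN+\cG).$$
Take $C_*=C_p+1$, and then $\e$ so small that $C\e\leq\sigma/2$. Only scales $\ell\lesssim\delta$ contribute to $\cN$. For $\delta$ small we thus get $\cN\leq\frac12\cN+\cG$.
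\end{proof}

\section{Setting up the global analysis}\label{sglob}

We return to $\R^N$, and all functions are radial if $N\geq2$. Near $\Gamma_j$ we identify a function $\varphi$ with the function $\tilde\varphi_j$ of one variable defined by
$$\varphi(t,r)=(r_j/r)^{\frac{N-1}2}\tilde\varphi_j(t,r-r_j),$$
the prefactor being $1$ if $N=1$. This multiplies the squared $L^2$ norm by a constant, and turns \eqref{nls} into \eqref{nlsloc} with
$$V=-\frac{(N-1)(N-3)}{8r^2},\qquad\kappa=(r_j/r)^{(N-1)q}.$$
Let $\Gamma=\bigcup\Gamma_j$. From now on $d$ denotes a function which is smooth and positive outside $\{0\}\times\Gamma$, equals $d(t,r-r_j)$ near $\Gamma_j$, and equals $1$ away from $\Gamma$. Thus $|t|^\nu\lesssim d\lesssim1$.

\subsection{Parameters and function spaces}

Fix an even integer $n_0>\max(k,4N+2)$. For a large integer $n$, let
$$\theta=Mn+C_*,\qquad K=n-n_0-1 .$$
Since $\nu M<1$, we can choose $n$ so that
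\be\label{param}
K\geq\nu\theta+2,
\ee
and so that $n,\theta,K$ exceed the finitely many constants depending only on $(N,p,n_0)$ which appear below. At fixed time we let
$$\|f\|_{n,\theta}=\sum_{j\leq n}\big\|d^{Mj-\theta}\la x\ra^{n-j}\nabla^jf\big\|_{L^2(\R^N)},$$
and on $(t_0,0)$ we use the norms
\begin{gather*}
\|f\|_{\cY}^2=\int_{t_0}^0\|f(t)\|_{n,\theta}^2dt,\qquad\|\varphi\|_{\cX_1}=\sup_t\|\varphi(t)\|_{n,3\theta/4},\\
\|\varphi\|_{\cX_2}=\sup_t\big(|t|^{-K}\|\varphi(t)\|_{L^2}+|t|^{-K/2}\|\varphi(t)\|_{\Sigma^{n_0}}\big).
\end{gather*}
All the constants below are independent of $t_0$, for $t_0$ close to $0$.

\subsection{The global profile}

We take $U=e^\Phi$. Near $\Gamma_j$, $\Phi$ is the logarithm of the approximate solution of Proposition \ref{wkb}, with $m=\theta+1$ and with the profile $P_{A_j}$.

Away from $\Gamma$ we keep $U$ non vanishing, a device used by Cazenave and Naumkin \cite{CN} to handle non smooth powers. Let $\Phi^\infty=\sum_{i\leq n}t^i\Phi_i$, where $\Phi_0=-(N+1)\log\la x\ra$ and the other $\Phi_i$ are chosen so that
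$$i\Phi^\infty_t+\tfrac12\big(\Delta\Phi^\infty+\nabla\Phi^\infty\cdot\nabla\Phi^\infty\big)+e^{2q\Re\Phi^\infty}=O(t^n).$$
By induction, $\Phi_i$ is a symbol of order $-2i$ for $i\geq1$, and the remainder is a symbol of order $-2n-2$. We glue the local logarithms and $\Phi^\infty$ with a time independent partition of unity. For $t$ close to $0$,
\be\label{propU}
1\lesssim\la x\ra^{N+1}|U|\lesssim d^{-1/2},\qquad|\nabla^j\Phi|\lesssim d^{-Mj}\quad(j\geq1),
\ee
and $\mathcal E=iU_t+\frac12\Delta U+|U|^{2q}U$ satisfies $\sup_t\|\mathcal E(t)\|_{n,\theta}<\infty$. The linearized operator is
$$L=i\pa_t+\tfrac12\Delta+\cV,\qquad\cV\varphi=|U|^{2q}\varphi+2q|U|^{2q-2}U\Re(\overline U\varphi).$$

\subsection{An approximate right inverse}

\begin{Lemma}\label{inv1}
There is a linear map $f\mapsto(\varphi,g)$ such that
$$L\varphi=f+g,\qquad\|\varphi\|_{\cX_1}+\|g\|_{\cX_2}\lesssim\|f\|_{\cY}.$$
\end{Lemma}

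\begin{proof}
Let $\chi^{(0)},\dots,\chi^{(3)}$ be time independent cut offs, equal to $1$ near $\Gamma$ and supported very close to it, each one being $1$ near the support of the next. Extend $f$ by zero for $t<t_0$. Near each $\Gamma_j$, solve $L\varphi^\flat=\chi^{(0)}f$ by Proposition \ref{local}.

On a fixed time interval, $\chi^{(1)}\varphi^\flat$ has $n+1$ space derivatives in $L^2_{t,x}$ with weight exponent $\theta-1$. By the equation, its time derivative has $n-1$ space derivatives with exponent $\theta-1-2M$. Differentiating the weighted $H^n$ norm in time and integrating once by parts, we get $\|\chi^{(1)}\varphi^\flat\|_{\cX_1}\lesssim\|f\|_\cY$, since $\frac34\theta+M\leq\theta-1$.

The remainder
$$e=f-L(\chi^{(1)}\varphi^\flat)=(1-\chi^{(1)})f-\tfrac12[\Delta,\chi^{(1)}]\varphi^\flat$$
is bounded in $L^2_t\Sigma^n$ and vanishes near the support of $\chi^{(2)}$. Let $\psi$ solve
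$$i\psi_t+\tfrac12\Delta\psi+(1-\chi^{(3)})\cV\psi=e,\qquad\psi(0)=0 .$$
The coefficients have bounded derivatives, so $\|\psi\|_{L^\infty\Sigma^n}\lesssim\|f\|_\cY$. If $\chi$ is a cut off with $\chi e=0$, the energy estimate for $\chi\psi$ gives
$$\|\chi\psi(t)\|_{H^j}\lesssim\int_t^0\|\psi\|_{H^{j+1}({\rm supp}\,\chi)}dt' .$$
Iterating this $K$ times, we find that $\psi(t)$ is $O(|t|^K\|f\|_\cY)$ in $H^{n_0+1}$ near the support of $\chi^{(2)}$. We may therefore take
$$\varphi=\chi^{(1)}\varphi^\flat+(1-\chi^{(2)})\psi,\qquad g=-\tfrac12[\Delta,\chi^{(2)}]\psi .\qedhere$$
\end{proof}

\subsection{The high frequency estimate}

To absorb $g$, we remove the unstable band from $L$. Let $\Lambda_t=|t|^{-\nu M}$, and let $P$ be the one dimensional Fourier multiplier with symbol $p_0(\xi/\Lambda_t)$, where $p_0\in\mathcal C_c^\infty$ is real, even and equal to $1$ near $0$. Let $\chi,\chi'$ be cut offs near the origin of $\R$, with $\chi'=1$ near $0$ and $\chi=1$ on the support of $\chi'$. Near each $\Gamma_j$, with the notation of \eqref{defL}, we set
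$$a+ic=\chi e^{-iS}\tilde\varphi_j,\qquad W_1=\chi'W,\qquad\widetilde{(\cB\varphi)}_j=\chi e^{iS}P(W_1a),$$
and $\cB\varphi=0$ elsewhere.

Each derivative of $\cB\varphi$ costs $\Lambda_t$. Moreover $|W_1|\lesssim|t|^{-2}$, and $d^{Mj-\theta}\lesssim\Lambda_t^{-j}|t|^{-\nu\theta}$ for $j\leq n$. Hence by \eqref{param},
\be\label{estB}
\|\cB\varphi(t)\|_{n,\theta}\lesssim|t|^{-2-\nu\theta}\|\varphi(t)\|_{L^2}\lesssim\|\varphi\|_{\cX_2}.
\ee

\begin{Lemma}\label{inv2}
There is a linear map $f\mapsto\varphi$ such that $(L-\cB)\varphi=f$ and $\|\varphi\|_{\cX_2}\lesssim|t_0|\,\|f\|_{\cX_2}$.
\end{Lemma}

\begin{proof}
We solve backwards from $\varphi(t_*)=0$, prove bounds uniform in $t_*<0$, and let $t_*\uparrow0$. The estimate \eqref{L2} below shows that these solutions converge.

{\bf step 1} The $L^2$ estimate. A direct computation gives
\be\label{mass}
\frac d{dt}\|\varphi\|_{L^2}^2=2\sum_j|\Gamma_j|\,\la(1-P)W_1a,c\ra+O\big(\|\varphi\|_{L^2}^2+\|f\|_{L^2}\|\varphi\|_{L^2}\big).
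\ee
We cancel the first term with a corrector. Let $\cK=(1-P)(-\pa_x^2)^{-1}$. Its kernel is $\Lambda_t^{-1}k_0(\Lambda_tx)$, where $k_0$ is Lipschitz and $k_0,k_0'$ decay rapidly. Hence, in operator norm on $L^2$ and for any Lipschitz function $b$,
\begin{gather*}
\|\cK\|+\Lambda_t^{-1}\|\pa_x\cK\|+|t|\,\|\pa_t\cK\|\lesssim\Lambda_t^{-2},\\
\Lambda_t\|[b,\cK]\pa_x\|+\|[b,P]\|\lesssim\Lambda_t^{-1}\|b_x\|_{L^\infty}.
\end{gather*}

The term $\cB\varphi$ only enters the real part of the equation for $a+ic$. The imaginary part reads
$$\cD a=-\tfrac12c_{xx}-Zc+\pa_xe_1+e_0,\qquad\|e_0\|_{L^2}+\|e_1\|_{L^2}\lesssim\|\varphi\|_{L^2}+\|f\|_{L^2},$$
where $e_1$ comes from the cut off and is bounded by $\|\varphi\|_{L^2}$ alone. We insert this in
$$\frac d{dt}\la W_1\cK a,a\ra=\la\cD a,(W_1\cK+\cK W_1)a\ra+\la[\cD,W_1\cK]a,a\ra ,$$
and use
$$-\pa_x^2(W_1\cK+\cK W_1)=2(1-P)W_1+[P,W_1]-2(\pa_xW_1)\pa_x\cK-(\pa_x^2W_1)\cK .$$
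The main term is $\la(1-P)W_1a,c\ra$. The other quadratic terms are bounded by $\|\varphi\|_{L^2}^2$ times the sum of the supremum norms of
$$\frac{W_1}{\Lambda_t},\quad\frac{\pa_xW_1}{\Lambda_t},\quad\frac{\pa_x^2W_1}{\Lambda_t^2},\quad\frac{|\pa_tW_1|+|S_x\pa_xW_1|}{\Lambda_t^2},$$
and of $\Lambda_t^{-2}\|W_1\|_{L^\infty}(|t|^{-1}+\|S_{xx}\|_{L^\infty}+\|Z\|_{L^\infty})$.

Recall that $W\in\cS^{-2\gamma}$, $S_x\in\cS^{-\gamma}$, $Z\in\cS^{-2}$, $d\gtrsim|t|^\nu$ and $\Lambda_t^2=|t|^{-\nu(2\gamma+1)}$. All these quantities are therefore $O(|t|^{-1+\nu/4})$, and $\Lambda_t^{-2}\|W_1\|_{L^\infty}=o(1)$. It follows that
$$E=\|\varphi\|_{L^2}^2-2\sum_j|\Gamma_j|\,\la W_1\cK a,a\ra$$
is equivalent to $\|\varphi\|_{L^2}^2$ and, by \eqref{mass}, satisfies $|E'|\lesssim|t|^{-1+\nu/4}E+\|f\|_{L^2}\sqrt E$. The coefficient is integrable, and Gronwall's lemma yields
\be\label{L2}
\|\varphi(t)\|_{L^2}\lesssim\int_t^0\|f(t')\|_{L^2}dt' .
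\ee

{\bf step 2} Derivatives. Let $\mathcal H=(-\Delta+|x|^2)^{n_0/2}$. With $C=C(p,n_0)$, we have
\begin{gather*}
\|[\Delta,\mathcal H]\varphi\|_{L^2}\lesssim\|\varphi\|_{\Sigma^{n_0}},\qquad\|[\cV,\mathcal H]\varphi\|_{L^2}\lesssim|t|^{-C}\|\varphi\|_{\Sigma^{n_0-1}},\\
\|\mathcal H\cB\varphi\|_{L^2}+\|\cB\mathcal H\varphi\|_{L^2}\lesssim|t|^{-C}\|\varphi\|_{L^2}.
\end{gather*}
We apply \eqref{L2} to $\mathcal H\varphi$ and interpolate, which gives
$$\|\varphi(t)\|_{\Sigma^{n_0}}\lesssim\int_t^0\big(\|f\|_{\Sigma^{n_0}}+\|\varphi\|_{\Sigma^{n_0}}+|t'|^{-Cn_0}\|\varphi\|_{L^2}\big)dt' .$$
Since $K\geq2Cn_0$, the conclusion follows from \eqref{L2} and Gronwall's lemma.
\end{proof}

\section{Existence of strong collapse}\label{sconc}

\subsection{Nonlinear estimates}

The function $U+\varphi$ solves \eqref{nls} if and only if
\be\label{eqphi}
L\varphi=-\mathcal E-\mathcal Q(\varphi),\qquad\mathcal Q(\varphi)=|U|^{2q}U\,G(\varphi/U),
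\ee
where $G(\zeta)=|1+\zeta|^{2q}(1+\zeta)-1-\zeta-2q\Re\zeta$ is smooth for $|\zeta|\leq\frac12$ and vanishes to second order at $0$. Let
$$\mathcal R(\varphi_1,\varphi_2)=\mathcal Q(\varphi_1+\varphi_2)-\mathcal Q(\varphi_1).$$

\begin{Lemma}\label{nonlin}
On a small ball $\mathbb B$ centered at $0$ in $\cX_1\times\cX_2$, the map $\varphi_1\mapsto\mathcal Q(\varphi_1)$ is Lipschitz for the norm $\sup_t\|\cdot\|_{n,\theta}$, and $\mathcal R$ is Lipschitz with values in $\cX_2$. The radius and the Lipschitz constants do not depend on $t_0$.
\end{Lemma}

\begin{proof}
We use \eqref{propU} and Sobolev's inequality, on balls of radius comparable to $d^M$ for $\varphi_1$ and on unit balls for $\varphi_2$. Derivatives of order at most half of the maximal one carry enough decay in $x$ to allow division by $U$. We get
\be\label{point}
\begin{aligned}
d^{Mj}|\nabla^j(\varphi_1/U)|&\lesssim d^{\theta/2}\|\varphi_1\|_{\cX_1}&&\mbox{for }j\leq n/2,\\
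|\nabla^j(\varphi_2/U)|&\lesssim|t|^{K/4}\|\varphi_2\|_{\cX_2}&&\mbox{for }j\leq n_0/2 .
\end{aligned}
\ee
In particular $|\varphi_1/U|+|\varphi_2/U|\leq\frac12$ on $\mathbb B$.

Expand $d^{Mj}\nabla^j\mathcal Q(\varphi_1)$, $j\leq n$, by Taylor's formula and the Leibniz rule. Each term has at least two factors involving $\varphi_1$. We estimate the one with most derivatives in $L^2$, and the others by \eqref{point}. This gains $d^{\theta/2}$ and loses $|U|^{2q}\lesssim d^{-2\gamma}$, which suffices because $\frac34\theta+\frac12\theta-2\gamma\geq\theta$.

Each term of $\nabla^j\mathcal R$, $j\leq n_0$, has at least one factor involving $\varphi_2$, and at least two factors in all. We estimate in $L^2$ the $\varphi_2$ factor with most derivatives. By \eqref{point} and $|t|\lesssim d$, every other factor is $O(d^{\theta/2-Mn_0}+d^{K/4})$. This compensates the coefficients, which are $O(d^{-2\gamma-Mn_0})$.

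Differences are expanded in the same way, one of the factors being the increment.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

{\bf step 1} The fixed point. Given $(\varphi_1,\varphi_2)\in\mathbb B$, let
$$f=-\mathcal E-\mathcal Q(\varphi_1)-\cB\varphi_2 .$$
Let $(\varphi_1',g)$ be associated with $f$ by Lemma \ref{inv1}, and let $\varphi'_2$ be the solution given by Lemma \ref{inv2} of
$$(L-\cB)\varphi_2'=-g-\mathcal R(\varphi_1,\varphi_2).$$

The norm of $\cY$ is an $L^2$ norm in time. By Lemma \ref{nonlin} and \eqref{estB}, the size of $f$ in $\cY$ and its Lipschitz constant are therefore $O(|t_0|^{1/2})$. Lemma \ref{inv2} gains a factor $|t_0|$. For $|t_0|$ small, $(\varphi_1,\varphi_2)\mapsto(\varphi_1',\varphi_2')$ is thus a contraction of $\mathbb B$. At its fixed point,
$$L(\varphi_1+\varphi_2)=(f+g)+(\cB\varphi_2-g-\mathcal R)=-\mathcal E-\mathcal Q(\varphi_1+\varphi_2),$$
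which is \eqref{eqphi}.

Hence $u=U+\varphi_1+\varphi_2$ solves \eqref{nls}. It has finite variance and is bounded in $H^{n_0}$ on compact subintervals of $[t_0,0)$. By the equation it is continuous with values in $H^k$, as $k<n_0$.

\smallskip
{\bf step 2} Concentration. By \eqref{point}, $|u|^2=|U|^2(1+O(d))$. Near $\Gamma_j$, Proposition \ref{wkb} then gives
$$|u(t,r)|^2=\rho_j(t,r-r_j)\big(1+O(d^{\eta/2})\big),$$
where $\rho_j$ is the density of Lemma \ref{flow}, scaled so that its profile is $P_{A_j}$. Statement (ii) follows from Lemma \ref{flow} (iii).

Outside $\Gamma$, the functions $U$ and $\varphi_1$ extend continuously to $t=0$, the latter because of its equation, while $\varphi_2\to0$. So $u(t)$ converges pointwise to some $u^*$, and $u^*\in L^2$ by Fatou's lemma. In the regions $|r-r_j|\leq C_0|t|^\nu$ we apply dominated convergence in the variable $\xi$, using $\rho_j\lesssim|t|^{-\nu}$. This produces the measures $m_j\delta_{\Gamma_j}$. In the complement, \eqref{tail} and \eqref{propU} provide an integrable majorant of $|u(t)|^2$, and the limit is $|u^*|^2$. This proves \eqref{conc}.

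\smallskip
{\bf step 3} The blow up speed. The functions $\varphi_1,\varphi_2$ are bounded in $H^1$, and so is $U$ away from $\Gamma$. Near $\Gamma_j$,
$$|\nabla U|^2=\rho_jv_j^2+O(d^{-1-2\gamma+\eta/2}),\qquad\rho_jv_j^2\lesssim d^{-1-2\gamma}.$$
Since $\gamma\nu=1-\nu=\frac{p-1}{p+3}$, dominated convergence in $\xi$ and Lemma \ref{flow} (iii) give
$$|t|^{2-2\nu}\|\nabla u(t)\|_{L^2}^2\to\nu^2\sum_j|\Gamma_j|\int\xi^2P_{A_j}(\xi)\,d\xi,$$
which is (iii). \qed

\end{document}
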